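\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}[section]

\newcommand{\Can}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rest}{{\upharpoonright}}

\title[Homogeneous compacta of countable $\pi$-character]
{On homogeneous compacta of countable $\pi$-character}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Answering a question of R. de la Vega, we prove in ZFC that homogeneous compacta of countable $\pi$-character can have arbitrarily large cardinality. In fact, every zero-dimensional compactum is a retract of such a space.

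We also show that for every zero-dimensional compactum $K$ there is a non-empty compactum $Y$ such that $K\times Y$ is homogeneous.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{dlV} R. de la Vega proved that $|X|\le 2^{t(X)}$ for every homogeneous compactum $X$. Juh\'asz and van Mill \cite{JvM} extended the countable case to homogeneous compacta that are covered by finitely many, or by countably many dense, countably tight subspaces. They conjectured that the same holds for all $\sigma$-countably tight (in short: $\sigma$-CT) homogeneous compacta. Their arguments show that $X$ has countable $\pi$-character, show separately that it has weight at most $\mathfrak c$, and then apply the inequality $|X|\le w(X)^{\pi\chi(X)}$ of \cite{vM05}. The aim of this paper is to decide whether the first step alone is enough. This is the question of de la Vega \cite{dlVth} whether
\begin{equation}\label{eq:dlV}
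|X|\le 2^{\pi\chi(X)}
\end{equation}
holds for every homogeneous compactum $X$. Since $\pi\chi(X)\le t(X)$ for compacta, \eqref{eq:dlV} would improve his theorem, and by \cite[Lemma 2.4]{JvM} it would imply the conjecture of Juh\'asz and van Mill.

Several approximations to \eqref{eq:dlV} are known, see the surveys \cite{AvM} and \cite{Ca}. The inequality is true if $\pi\chi(X)$ is multiplied by the density \cite{vD}, by the cellularity (see \cite{vM05}), or by the weak tightness \cite{BC}. In the other direction, van Mill \cite{vM03} obtained from $\mathrm{MA}+\neg\mathrm{CH}$ a homogeneous compactum of countable $\pi$-weight that is not first countable, but its cardinality is $\mathfrak c$. Recently Lipin and Reznichenko \cite{LR} constructed homogeneous spaces of countable $\pi$-character and arbitrarily large character that are \emph{countably} compact.

We shall prove in ZFC that \eqref{eq:dlV} is false, and that no function of the $\pi$-character can replace its right hand side: \emph{every zero-dimensional compactum is a retract of a homogeneous compactum of countable $\pi$-character} (theorem \ref{tm:main}). Thus the cardinality, the tightness and the cellularity of such spaces are all unbounded.

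The proof passes through a result of independent interest. Uspenskii \cite{U} showed that every space is a factor of a homogeneous space. The compact version of this fails, because by a result of Motorov the closure of the $\sin(1/x)$-curve is not even a retract of a homogeneous compactum, see \cite{Ar} and \cite{AvM}. The obstruction there comes from connectedness. Among zero-dimensional compacta, the first countable ones are factors of homogeneous compacta \cite{DP}. On the other hand, Kunen \cite{Ku} proved that the product of an infinite compact F-space with any member of a large class of compacta is not homogeneous. As far as we know, the general zero-dimensional case has been open, even for $\beta\omega$ and $\omega_1+1$. We show that \emph{every zero-dimensional compactum is a factor of a homogeneous compactum} (theorem \ref{tm:factor}).

All spaces are Hausdorff. A non-empty zero-dimensional compactum is called a \emph{Boolean space}. We write $\Can=\{0,1\}^\omega$, and $[b\rest n]=\{d\in\Can: d\rest n=b\rest n\}$ for $b\in\Can$ and $n<\omega$.

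\section{Absorption yields homogeneity}

Let us call a map $p:W\to K$ between Boolean spaces a \emph{projection} if there are a space $L$ and a homeomorphism of $W$ onto $K\times L$ whose first coordinate is $p$. We say that $W$ \emph{absorbs} $K$ if for all points $w\in W$ and $k\in K$ there is a projection $p:W\to K$ with $p(w)=k$. A composition of projections is a projection, hence absorption is transitive.

All our homogeneous spaces will come from the following lemma. Its proof is the familiar trick of the Eilenberg swindle and of Pe\l czy\'nski's decomposition method.

\begin{lemma}\label{lm:swindle}
If $\{K_n:n<\omega\}$ are Boolean spaces and $K_{n+1}$ absorbs $K_n$ for each $n$, then $X=\prod_{n<\omega}K_n$ is homogeneous.
\end{lemma}

\begin{proof}
We use $\cong$ for homeomorphism of pointed spaces. Fix $x,y\in X$ and an injection $m:\omega\times\omega\to\omega$ such that $m(n,r)>n$ for all $n,r$. By transitivity, the pointed space $(K_n,y_n)$ is a factor of $(K_{m(n,r)},x_{m(n,r)})$. Collecting these factors, we get
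$$(X,x)\cong (X,y)^\omega\times(L,z)$$
for some pointed space $(L,z)$. Consequently $(X,x)\cong(X,x)\times(X,y)$. By symmetry, $(X,y)\cong(X,x)\times(X,y)$ as well.
\end{proof}

\section{A factor theorem}\label{sec:factor}

The aim of this section is to show that every Boolean space is absorbed by another one. We fix a Boolean space $K$, an infinite cardinal $\kappa$, and for every $k\in K$ clopen sets $U(k,\alpha)\subset K$ such that
$$\bigcap\{U(k,\alpha):\alpha<\kappa\}=\{k\}.$$
We also fix arbitrary natural numbers $\ell(k,\alpha)$. These numbers, as well as the coordinate in $\Can$ that appears below, will only be exploited in section \ref{sec:pichi}.

The members of $I=\Can\times K\times\{0,1\}^\kappa$ are called \emph{letters}, and the \emph{block} of the letter $(b,k,f)$ is the pair $(b,k)$. If $i=(b,k,f)$ and $j=(b,k,f')$ are distinct letters of the same block and $\alpha$ is the first place where $f$ and $f'$ differ, then we put
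$$O(i,j)=[b\rest\ell(k,\alpha)]\times\big(K\setminus U(k,\alpha)\big).$$
For all other pairs of letters, including those with $i=j$, we put $O(i,j)=\emptyset$. So $O(i,j)=O(j,i)$ is a clopen rectangle in $\Can\times K$.

Our space will have a $K$-valued coordinate for each letter, and the coordinates $i$ and $j$ will not both be allowed to fall into $O(i,j)$. This will force every point of $K$ to occur as a coordinate. To turn the coordinate maps into projections we need further coordinates, indexed by terms.

\emph{Terms} and their blocks are defined by recursion. Assume that $j$ is a letter, $u_1,\dots,u_r$ (where $r\ge0$) are distinct terms having the same block as $j$, and $m_1,\dots,m_r$ are non-zero integers. Then
$$t=(j,\ m_1u_1+\dots+m_ru_r)$$
is a term, and its block is that of $j$. The sum is formal, i.e.\ it is taken in the free abelian group on the terms. We identify the letter $j$ with the term $(j,0)$ and denote the set of all terms by $J$.

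For $t$ as above, $\bar t=j$ is the \emph{root} of $t$, and $(b(t),k(t))$ denotes its block. For any $u\in J$ we write $t[u]$ for the coefficient of $u$ in the above sum, so $t[u]=0$ unless $u$ is one of $u_1,\dots,u_r$. Finally,
$$\Lambda(t)=\{j\}\cup\Lambda(u_1)\cup\dots\cup\Lambda(u_r)$$
is the finite set of letters occurring in $t$.

For $s\in J$ let $\Phi_s$ be the group of all functions $\varphi:I\to\mathbb Z$ that vanish both on $\Lambda(s)$ and outside the block of $s$. For $\varphi\in\Phi_s$ we define $g_s^\varphi:J\to J$ by the recursion
$$g_s^\varphi\Big(j,\ \sum_u m_u u\Big)=\Big(j,\ \sum_u m_u\,g_s^\varphi(u)+\varphi(j)\,s\Big).$$

\begin{lemma}\label{lm:g}
Let $s,t\in J$, $\varphi\in\Phi_s$ and $g=g_s^\varphi$.
\begin{enumerate}[(1)]
\item The term $g(t)$ has the same root as $t$, and $\Lambda(g(t))\subset\Lambda(t)\cup\Lambda(s)$. It depends on $\varphi$ only through $\varphi\rest\Lambda(t)$, and equals $t$ if this restriction is zero. In particular, $g$ fixes $s$ and all terms outside the block of $s$.
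\item We have $g_s^\varphi\circ g_s^\psi=g_s^{\varphi+\psi}$ for $\psi\in\Phi_s$. Hence $g$ is a permutation of $J$ with inverse $g_s^{-\varphi}$.
\item We have $g(t)[g(u)]=t[u]$ for $u\ne s$, while $g(t)[s]=t[s]+\varphi(\bar t)$.
\item If $i\in I$, $\varphi(i)=0$ and $h=g_i^\psi$ with $\psi\in\Phi_i$, then $\varphi\in\Phi_{h(s)}$ and $h\circ g_s^\varphi=g_{h(s)}^\varphi\circ h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is immediate by induction on $t$. So is (2), because $g(s)=s$. Item (3) can be read off the definition, as $g$ is a permutation that fixes $s$.

In (4) we have $\varphi\in\Phi_{h(s)}$ by (1). Put $g'=g_{h(s)}^\varphi$ and let $t=(j,\sum m_uu)$. Then
\begin{align*}
h(g(t))&=\Big(j,\ \sum m_u\,h(g(u))+\varphi(j)\,h(s)+\psi(j)\,i\Big),\\
g'(h(t))&=\Big(j,\ \sum m_u\,g'(h(u))+\psi(j)\,g'(i)+\varphi(j)\,h(s)\Big).
\end{align*}
Since $\varphi(i)=0$ gives $g'(i)=i$, these are equal by induction.
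\end{proof}

Now let $W$ consist of those points $(d,e)\in\Can\times K^J$ that satisfy the following two conditions for all $s,t\in J$:
\begin{enumerate}
\item[(W1)] if $s[t]=t[s]=0$, then $(d,e(s))\notin O(\bar s,\bar t)$ or $(d,e(t))\notin O(\bar s,\bar t)$;
\item[(W2)] if $t[s]<0$, then $(d,e(t))\notin O(\bar s,\bar t)$.
\end{enumerate}
For $s\in J$, $d\in\Can$ and $a\in K$ we define $\eps_s(d,a):I\to\{0,1\}$ by
$$\eps_s(d,a)(j)=1\iff(d,a)\in O(\bar s,j).$$
This function depends on $s$ only through $\bar s$, it vanishes at $\bar s$ and outside the block of $s$, and it is identically zero if $a=k(s)$. Hence $(d,e)\in W$ if $e(t)=k(t)$ for all $t$. As $W$ is closed in $\Can\times K^J$, it is a Boolean space. For $i\in I$ we define $p_i:W\to K$ by $p_i(d,e)=e(i)$.

The next lemma says that for each $k\in K$ the sets $p_i^{-1}(k)$ cover $W$. The idea of covering a compactum by thin sets through a pigeonhole argument goes back to Kunen, van Mill and Mills \cite{KvMM}.

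\begin{lemma}\label{lm:cover}
For every $w\in W$ and $k\in K$ there is $i\in I$ with $p_i(w)=k$.
\end{lemma}

\begin{proof}
Let $w=(d,e)$, and for $f\in\{0,1\}^\kappa$ let $x_f$ be the value of $e$ at the letter $(d,k,f)$. If $f$ and $f'$ first differ at $\alpha$, then by (W1) at least one of $x_f,x_{f'}$ belongs to $U(k,\alpha)$. Hence every $\sigma\in\{0,1\}^\alpha$ with $\alpha<\kappa$ has an extension $\sigma'\in\{0,1\}^{\alpha+1}$ such that $x_f\in U(k,\alpha)$ for \emph{all} $f\supset\sigma'$. Following these extensions, and taking unions at limit stages, we obtain $f\in\{0,1\}^\kappa$ with $x_f\in\bigcap_{\alpha<\kappa}U(k,\alpha)=\{k\}$.
\end{proof}

Next we describe how one coordinate may be changed without leaving $W$. Given $w=(d,e)\in W$, $s\in J$ and $a\in K$, consider
\begin{equation}\label{eq:phi}
\varphi=\eps_s(d,e(s))-\eps_s(d,a).
\end{equation}
If $\varphi$ vanishes on $\Lambda(s)$, then $\varphi\in\Phi_s$ and we put $T_s^a(w)=(d,e')$, where
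$$e'(s)=a\qquad\text{and}\qquad e'(t)=e(g_s^\varphi(t))\ \text{ for }t\ne s.$$
Otherwise $T_s^a(w)$ is undefined. Note that $T_s^a$ only changes coordinates in the block of $s$, and that $T_i^a$ is defined on all of $W$ if $i$ is a letter.

\begin{lemma}\label{lm:T}
If $w\in W$ and $T_s^a(w)$ is defined, then $T_s^a(w)\in W$.
\end{lemma}

\begin{proof}
We keep the above notation and put $g=g_s^\varphi$. If $t,u\ne s$ then, by (1) and (3) of lemma \ref{lm:g}, the conditions imposed on $(d,e')$ by the pair $\{t,u\}$ are just those imposed on $(d,e)$ by $\{g(t),g(u)\}$. As $O(\bar s,\bar s)=\emptyset$, it remains to check the pairs $\{s,t\}$ with $t\ne s$.

\smallskip

{\bf Case 1.} $s[t]\ne0$. Then $\Lambda(t)\subset\Lambda(s)$, so $g(t)=t$ and $\varphi(\bar t)=0$. Thus $e'(t)=e(t)$, and $(d,a)\in O(\bar s,\bar t)$ holds if and only if $(d,e(s))\in O(\bar s,\bar t)$. So the conditions for $\{s,t\}$ remain valid.

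\smallskip

{\bf Case 2.} $s[t]=0$. Then the conditions imposed on $(d,e')$ by $\{s,t\}$ amount to the single implication
$$t[s]<\eps_s(d,a)(\bar t)\ \Longrightarrow\ (d,e'(t))\notin O(\bar s,\bar t).$$
We also have $s[g(t)]=g(s)[g(t)]=s[t]=0$, so the conditions imposed on $(d,e)$ by $\{s,g(t)\}$ amount to
$$g(t)[s]<\eps_s(d,e(s))(\bar t)\ \Longrightarrow\ (d,e(g(t)))\notin O(\bar s,\bar t).$$
Since $g(t)[s]=t[s]+\varphi(\bar t)$, the two implications are equivalent by \eqref{eq:phi}.
\end{proof}

\begin{lemma}\label{lm:proj}
For each $i\in I$ the map $p_i$ is a projection. More precisely, $W$ can be identified with a product $K\times L$ so that $p_i(x,v)=x$ and $T_i^a(x,v)=(a,v)$.
\end{lemma}

\begin{proof}
The map $(a,w)\mapsto T_i^a(w)$ from $K\times W$ to $W$ is continuous. Indeed, each value $\varphi(j)$ of the function \eqref{eq:phi} is locally constant in $(a,w)$. By lemma \ref{lm:g}(1), so is $g_i^\varphi(t)$ for each fixed $t$.

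Lemma \ref{lm:g}(2) yields $T_i^{a'}\circ T_i^a=T_i^{a'}$, and clearly $T_i^{p_i(w)}(w)=w$. Put $k=k(i)$ and $L=p_i^{-1}(k)$. Then $w\mapsto(p_i(w),T_i^k(w))$ and $(a,v)\mapsto T_i^a(v)$ are mutually inverse continuous maps between $W$ and $K\times L$, and this identification is as required.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{tm:factor}
For every Boolean space $K$ there is a Boolean space $Y$ such that $K\times Y$ is homogeneous.
\end{theorem}

\begin{proof}
By lemmas \ref{lm:cover} and \ref{lm:proj}, $W$ absorbs $K$. Starting with $K_0=K$ and repeating the construction, we get a sequence as in lemma \ref{lm:swindle}. Put $Y=\prod_{n\ge1}K_n$.
\end{proof}

In particular, $\beta\omega$, $\beta\omega\setminus\omega$ and all compact ordinals are factors of homogeneous compacta.

\section{Thick spaces}

Countable $\pi$-character is preserved by countable products. In view of lemma \ref{lm:swindle}, we therefore look for a class of Boolean spaces of countable $\pi$-character in which every member is absorbed by another member. In this section we introduce such a class, together with a way of producing its members.

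If $E$ is an equivalence relation, then $E(x)$ denotes the class of $x$, and a set is \emph{$E$-saturated} if it is a union of classes. A \emph{gauge} on a Boolean space $Z$ is a family $\cE$ of equivalence relations on $Z$ such that
\begin{enumerate}
\item[(G1)] any two members of $\cE$ have a common refinement in $\cE$;
\item[(G2)] for each $x\in Z$ there are relations $E_n^x\in\cE$ $(n<\omega)$ such that $\{x\}$ is the intersection of a family of clopen sets, each of which is $E_n^x$-saturated for some $n$.
\end{enumerate}
We may and shall assume that $E_{n+1}^x$ refines $E_n^x$. By compactness, every neighbourhood of $x$ includes a clopen neighbourhood of $x$ that is $E_n^x$-saturated for some $n$. It follows, by compactness and (G1), that every clopen subset of $Z$ is $E$-saturated for some $E\in\cE$.

The gauge $\cE$ is \emph{thick} if $E(x)$ has non-empty interior for all $E\in\cE$ and $x\in Z$. A Boolean space is \emph{thick} if it admits a thick gauge. In this case the interiors of the sets $E_n^x(x)$ form a local $\pi$-base at $x$, so we have the following.

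\begin{lemma}\label{lm:pichi}
Every thick space has countable $\pi$-character.
\end{lemma}

The following construction is an iterated variant of the Alexandroff duplicate. Let $\cC$ be a non-empty family of non-empty closed subsets of a Boolean space $Z$. Put $\lambda=|\cC|$, give $D=\cC\times\lambda\times\omega$ the discrete topology, and let $A=D\cup\{\infty\}$ be its one-point compactification. We write $C_\delta=C$ for $\delta=(C,\xi,m)\in D$, and $C_\infty=Z$. Then
$$Z[\cC]=\{(w,z)\in Z\times A^\omega: w\in C_{z(r)}\text{ for all }r<\omega\}$$
is closed in $Z\times A^\omega$, hence it is a Boolean space. The points $(w,z)$ for which $z$ is constantly $\infty$ form a retract of $Z[\cC]$ that is homeomorphic to $Z$.

\begin{lemma}\label{lm:thick}
Assume that $\cR$ is a gauge on $Z$ such that
\begin{enumerate}[(1)]
\item every member of $\cC$ is $R$-saturated for some $R\in\cR$;
\item every class of every $R\in\cR$ includes a member of $\cC$.
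\end{enumerate}
Then $Z[\cC]$ is thick.
\end{lemma}

\begin{proof}
Put $D_n=\{(C,\xi,m)\in D:m<n\}$. For $R\in\cR$ and $n<\omega$ we call $(w,z)$ and $(w',z')$ $R^{(n)}$-equivalent if $w\mathrel{R}w'$ and, for each $r<n$, the points $z(r)$ and $z'(r)$ are either equal or both outside $D_n$. These relations satisfy (G1). If $r<n$ and $\delta\in D_n$, then the clopen set $\{(w,z):z(r)=\delta\}$ and its complement are $R^{(n)}$-saturated. So if the relations $R_n$ witness (G2) at $w$, then the relations $R_n^{(n)}$ witness it at $(w,z)$.

To see that this gauge is thick, fix $R$, $n$ and $(w,z)\in Z[\cC]$. By (1), (G1) and (2), there is $C\in\cC$ with
$$C\subset R(w)\cap\bigcap_{r<n}C_{z(r)}.$$
For $r\le n$ put $\delta_r=z(r)$ if $r<n$ and $z(r)\in D_n$, and put $\delta_r=(C,0,n)$ otherwise. The set
$$\{(w',z')\in Z[\cC]: z'(r)=\delta_r\text{ for all }r\le n\}$$
is open. It is non-empty because $C\subset C_{\delta_r}$ for all $r\le n$. Finally, it lies in the $R^{(n)}$-class of $(w,z)$, since $(C,0,n)\notin D_n$ and $C_{\delta_n}=C\subset R(w)$.
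\end{proof}

If $\cR$ consists of the equality relation alone and $\cC$ of all singletons, then we obtain the following corollary.

\begin{corollary}\label{co:retract}
Every Boolean space is a retract of a thick space.
\end{corollary}

We also need to know when a projection survives the passage from $Z$ to $Z[\cC]$.

\begin{lemma}\label{lm:survive}
Let $Z=K\times L$. Assume that every member of $\cC$ is a finite disjoint union of sets $V\times F$, where $V$ is clopen in $K$ and $K\times F\in\cC$. Then the natural map $Z[\cC]\to Z\to K$ is a projection.
\end{lemma}

\begin{proof}
Let $D'$ be the set of those $\delta\in D$ for which $C_\delta$ has the form $K\times F$. Put
$$S=\bigcup_{\delta\in D}C_\delta\times\{\delta\}\qquad\text{and}\qquad S'=\bigcup_{\delta\in D'}C_\delta\times\{\delta\}.$$
We first define a homeomorphism $\theta:S\to S'$ that preserves the coordinate in $Z$. For each $\delta\in D\setminus D'$ cut $C_\delta\times\{\delta\}$ into finitely many pieces $(V\times F)\times\{\delta\}$ as in the assumption. There are at most $|D|$ pieces, and each member of $\cC$ equals $C_\delta$ for $|D|$ many $\delta$. So we may assign to each piece $(V\times F)\times\{\delta\}$ a one-to-one sequence $\delta_0,\delta_1,\dots$ of indices with $C_{\delta_n}=K\times F$, using disjoint sequences for distinct pieces. For $w\in V\times F$ we put
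$$\theta(w,\delta)=(w,\delta_0)\qquad\text{and}\qquad\theta(w,\delta_n)=(w,\delta_{n+1}),$$
and we let $\theta$ fix all remaining points. The sets being moved are open in $S$, as is the set of remaining points, so $\theta$ is a homeomorphism onto $S'$.

Extend $\theta$ by the identity on $Z\times\{\infty\}$. We get a bijection between the compact subspaces $S\cup(Z\times\{\infty\})$ and $S'\cup(Z\times\{\infty\})$ of $Z\times A$. Its first coordinate is obviously continuous. So is the second, because for each $\delta\in D'$ the preimage of $C_\delta\times\{\delta\}$ is compact and open. Thus the extension is a homeomorphism as well.

Applying it to $(w,z(r))$ for every $r<\omega$, we obtain a homeomorphism of $Z[\cC]$ onto
$$\{(w,z)\in Z[\cC]: z(r)\in D'\cup\{\infty\}\text{ for all }r<\omega\}$$
that preserves $w$. Membership in the latter set does not depend on the $K$-coordinate of $w$, hence this set has the form $K\times L'$.
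\end{proof}

\section{Adding countable $\pi$-character}\label{sec:pichi}

We now combine the constructions of the last two sections. The crucial step is the following result.

\begin{theorem}\label{tm:absorb}
Every thick space is absorbed by a thick space.
\end{theorem}

The proof will be based on two lemmas, for which we first set the stage. Let $\cE$ be a thick gauge on $K$, with relations $E_n^k$ as in (G2). For a large enough $\kappa$ we may choose the sets $U(k,\alpha)$ and the numbers $\ell(k,\alpha)$ of section \ref{sec:factor} so that
$$U(k,\alpha)\ \text{ is }E^k_{\ell(k,\alpha)}\text{-saturated}.$$
Let $W$ be the resulting space. We keep all the notation of section \ref{sec:factor}.

Lemma \ref{lm:cover} used, at the point $(d,e)$, only the terms $t$ with $b(t)=d$. The other terms are restricted much more mildly:
\begin{equation}\label{eq:far}
\begin{gathered}
\text{if }\ b(t)\rest n\ne d\rest n=d'\rest n\ \text{ and }\ a'\in E_n^{k(t)}(a),\\
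\text{then }\ \eps_t(d,a)=\eps_t(d',a').
\end{gathered}
\end{equation}
Indeed, let $(b,k)$ be the block of $t$ and consider a rectangle $[b\rest\ell]\times(K\setminus U(k,\alpha))$, where $\ell=\ell(k,\alpha)$. If $\ell\ge n$, then neither $d$ nor $d'$ is in $[b\rest\ell]$. If $\ell<n$, then both or neither of them are, and $U(k,\alpha)$ is $E_n^k$-saturated.

This will let us find the members of a local $\pi$-base at $(d,e)$ over points of $\Can$ that are close to $d$ but different from it. Such a use of the Cantor set was suggested by the example in \cite{vM03}.

For $n<\omega$, a finite set $P\subset\Can$ and $\vec E=\langle E_t:t\in J\rangle\in\cE^J$ we define an equivalence relation $R(n,P,\vec E)$ on $W$. The points $(d,e)$ and $(d',e')$ are equivalent if $d\rest n=d'\rest n$ and
$$e(t)\mathrel{E_t}e'(t)\quad\text{whenever }\ b(t)\in P\ \text{ or }\ b(t)\rest n\ne d\rest n.$$
The family $\cR$ of all these relations is a gauge on $W$. Indeed, (G1) holds because $R(n,P,\vec E)$ gets finer if we increase $n$ and $P$ and refine the $E_t$. To check (G2) at $w=(d,e)$, put $R_n=R(n,\{d\},\langle E_n^{e(t)}:t\in J\rangle)$. For any $t\in J$ and $\alpha<\kappa$ the clopen set
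$$\{(d',e')\in W: d'\rest n=d\rest n\ \text{ and }\ e'(t)\in U(e(t),\alpha)\}$$
is $R_n$-saturated for all large enough $n$, and these saturated sets intersect in $\{w\}$.

By a \emph{partition} we shall mean a finite partition of $K$ into clopen sets, called cells. Let $\cC$ be the family of all non-empty closed sets $C\subset W$ with the following two properties:
\begin{enumerate}
\item[(C1)] $C$ is $R(n,\emptyset,\vec E)$-saturated for some $n$ and $\vec E$;
\item[(C2)] for every $s\in J$ there is a partition $\cP(C,s)$ such that $T_s^a(d,e)$ is defined and belongs to $C$ whenever $(d,e)\in C$ and $a$ is in the same cell as $e(s)$.
\end{enumerate}
Observe that for every $s\in J$ and finite $M\subset I$ there is a partition $\mathcal Q(s,M)$ such that $\eps_s(d,a)$ and $\eps_s(d,a')$ agree on $M$ whenever $d\in\Can$ and $a,a'$ are in the same cell. This is because each $O(\bar s,j)$ is a clopen rectangle.

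\begin{lemma}\label{lm:box}
Every class of every $R\in\cR$ includes a member of $\cC$.
\end{lemma}

\begin{proof}
Let $R=R(n,P,\vec E)$ and $w=(d,e)\in W$. Increasing $n$, we may assume that $P\cap[d\rest n]\subset\{d\}$. Choose $d'\in[d\rest n]$ and $m\ge n$ with $P\cap[d'\rest m]=\emptyset$, and put
\begin{align*}
J_0&=\{t\in J: b(t)\in P\text{ or }b(t)\rest n\ne d\rest n\},\\
J_1&=\{t\in J: b(t)\rest m\ne d'\rest m\}.
\end{align*}
Then $J_0\subset J_1$. Let $x_t=e(t)$ for $t\in J_0$ and $x_t=k(t)$ for all other $t$. For every $t\in J$ we have, pointwise on $I$,
\begin{equation}\label{eq:less}
\eps_t(d',x_t)\le\eps_t(d,e(t)).
\end{equation}
Indeed, for $t\notin J_0$ the left hand side is zero, and if $b(t)\rest n\ne d\rest n$ then equality holds by \eqref{eq:far}. In the remaining case $b(t)=d$ and $x_t=e(t)$, and \eqref{eq:less} holds because $d\in[b(t)\rest\ell]$ for every $\ell$.

Since $\cE$ is a thick gauge, for each $t\in J_1$ there is a non-empty clopen set
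$$V_t\subset E_t(x_t)\cap E_m^{k(t)}(x_t).$$
The closed set
$$C=\{(c,y)\in W: c\rest m=d'\rest m\ \text{ and }\ y(t)\in V_t\text{ for all }t\in J_1\}$$
is included in $R(w)$. We claim that $C\in\cC$.

Pick $y(t)\in V_t$ for $t\in J_1$ and put $y(t)=x_t$ otherwise. By \eqref{eq:far} and \eqref{eq:less} we have $\eps_t(d',y(t))\le\eps_t(d,e(t))$ for all $t$. So a failure of (W1) or (W2) at $(d',y)$ would be a failure at $(d,e)$ as well. Hence $(d',y)\in W$, and so $C\ne\emptyset$.

Condition (C1) holds, with $m$ in place of $n$, because each $V_t$ is saturated with respect to some member of $\cE$. To check (C2), assume first that $s\in J_1$. If $(c,y)\in C$ and $a\in V_s$, then $\eps_s(c,y(s))=\eps_s(c,a)$ by \eqref{eq:far}. So $T_s^a(c,y)$ is defined and arises by just replacing $y(s)$ with $a$. By lemma \ref{lm:T}, any partition having $V_s$ as a cell will do. If $s\notin J_1$, then $T_s^a$ changes no coordinate in $J_1$, so $\mathcal Q(s,\Lambda(s))$ will do, again by lemma \ref{lm:T}.
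\end{proof}

\begin{lemma}\label{lm:cyl}
If $C\in\cC$, $i\in I$ and $x\in K$, then the set
$$C^*=\{w\in W: T_i^x(w)\in C\}$$
is either empty or a member of $\cC$.
\end{lemma}

\begin{proof}
The set $C^*$ is closed, as $T_i^x$ is continuous. For $t\in J$ put
$$G(t)=\{g_i^\psi(t):\psi\in\Phi_i\text{ takes values in }\{-1,0,1\}\}.$$
By lemma \ref{lm:g}, $G(t)$ is a finite set containing $t$, and $u\in G(t)$ implies $t\in G(u)$.

\smallskip

{\bf Claim 1.} $C^*$ satisfies (C1).

\smallskip

Let $C$ be saturated with respect to $R=R(n,\emptyset,\vec E)$. For $t\in J$ choose $E_t'\in\cE$ that refines $E_u$ for all $u\in G(t)$, and let $E_i'$ refine $E_n^{k(i)}$ as well. It suffices to show that $T_i^x$ sends any two $R(n,\emptyset,\vec E')$-equivalent points $(d,e)$ and $(d',e')$ to $R$-equivalent points.

If $b(i)\rest n=d\rest n$ this is clear, since $T_i^x$ only changes coordinates that $R$ ignores at these points. Otherwise $\eps_i(d,e(i))=\eps_i(d',e'(i))$ and $\eps_i(d,x)=\eps_i(d',x)$ by \eqref{eq:far}. So the same permutation $h$ is used to compute both images. Their coordinates at $i$ both equal $x$. If $t\ne i$ and $b(t)\rest n\ne d\rest n$, then their coordinates at $t$ are $e(h(t))$ and $e'(h(t))$. These are $E'_{h(t)}$-equivalent, hence $E_t$-equivalent because $t\in G(h(t))$.

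\smallskip

{\bf Claim 2.} $C^*$ satisfies (C2).

\smallskip

For $s=i$ any partition works, since $T_i^x\circ T_i^a=T_i^x$. So let $s\ne i$, and take a partition that refines $\mathcal Q(s,\Lambda(s)\cup\{i\})$ and $\cP(C,u)$ for all $u\in G(s)$. Assume that $w=(d,e)\in C^*$ and that $a$ is in the same cell as $e(s)$. Put
$$\varphi=\eps_s(d,e(s))-\eps_s(d,a),\qquad\psi=\eps_i(d,e(i))-\eps_i(d,x),$$
and let $h=g_i^\psi$ and $u=h^{-1}(s)$. Then $u\in G(s)$ and $u\ne i$. The function $\varphi$ vanishes on $\Lambda(s)\cup\{i\}$, which includes $\Lambda(u)$. In particular, $T_s^a(w)$ is defined, and it belongs to $W$.

The coordinate of $T_i^x(w)\in C$ at $u$ is $e(h(u))=e(s)$. So, by the choice of our partition, $T_u^a(T_i^x(w))$ is defined and belongs to $C$. Thus we are done if we show that
\begin{equation}\label{eq:comm}
T_i^x(T_s^a(w))=T_u^a(T_i^x(w)).
\end{equation}
As $\varphi(i)=0$, both $g_s^\varphi$ and $g_u^\varphi$ fix $i$. Hence the coordinate of $T_s^a(w)$ at $i$ is $e(i)$, and $T_i^x$ uses the permutation $h$ on both sides of \eqref{eq:comm}. Since $\bar u=\bar s$, the permutation used by $T_u^a$ is $g_u^\varphi$. It follows that both sides have the coordinate $x$ at $i$ and the coordinate $a$ at $u$. At any other term $t$ their coordinates are $e(g_s^\varphi(h(t)))$ and $e(h(g_u^\varphi(t)))$, respectively. These are equal by lemma \ref{lm:g}(4), applied to $u$.
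\end{proof}

We can now give the proof of theorem \ref{tm:absorb}. By (C1) and lemma \ref{lm:box}, we may apply lemma \ref{lm:thick} to conclude that $W[\cC]$ is thick. To see that it absorbs $K$, let $(w,z)\in W[\cC]$ and $k\in K$. Lemma \ref{lm:cover} gives a letter $i$ with $p_i(w)=k$. Identify $W$ with $K\times L$ as in lemma \ref{lm:proj}. If $C\in\cC$ and $V$ is a cell of $\cP(C,i)$, then (C2) says that
$$C\cap(V\times L)=V\times F$$
for some $F\subset L$. For $x\in V$ we have $K\times F=(T_i^x)^{-1}[C]$, so by lemma \ref{lm:cyl} either $F=\emptyset$ or $K\times F\in\cC$. Thus, by lemma \ref{lm:survive}, the map $(w',z')\mapsto p_i(w')$ is a projection of $W[\cC]$ onto $K$. It sends $(w,z)$ to $k$, and so the proof of theorem \ref{tm:absorb} is complete.

\smallskip

Our main result now follows easily.

\begin{theorem}\label{tm:main}
Every Boolean space is a retract of a zero-dimensional homogeneous compactum of countable $\pi$-character. Every thick space is even a factor of one.
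\end{theorem}

\begin{proof}
By corollary \ref{co:retract}, it suffices to prove the second statement. Given a thick space $K_0$, theorem \ref{tm:absorb} yields thick spaces $K_n$ such that $K_{n+1}$ absorbs $K_n$ for all $n<\omega$. Their product is homogeneous by lemma \ref{lm:swindle}, and it has countable $\pi$-character by lemma \ref{lm:pichi}.
\end{proof}

\begin{corollary}\label{co:large}
For every infinite cardinal $\mu$ there is a homogeneous compactum $X$ such that $\pi\chi(X)=\omega$, while $|X|\ge2^\mu$, $t(X)\ge\mu$ and $c(X)\ge\mu$. In particular, \eqref{eq:dlV} is false.
\end{corollary}

\begin{proof}
Apply theorem \ref{tm:main} to the topological sum of $\{0,1\}^\mu$ and the one-point compactification of a discrete space of size $\mu$. Cardinality, tightness and cellularity do not increase when we pass to a retract. For $\mu=\mathfrak c$ we get $|X|>\mathfrak c=2^{\pi\chi(X)}$.
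\end{proof}

Thus the bound $c(X)\le\mathfrak c$ that van Douwen asked about (see \cite{Ku}) fails already for homogeneous compacta of countable $\pi$-character.

For uncountable $\mu$ these examples contain $\{0,1\}^{\omega_1}$, so by \cite[Lemma 2.4]{JvM} they are not $\sigma$-CT. They do show that the results of \cite{dlV} and \cite{JvM} cannot be derived from countable $\pi$-character alone. However, the quoted lemma gives more, namely that no closed subspace of a $\sigma$-CT compactum maps onto $\{0,1\}^{\omega_1}$. We do not know if this suffices.

\begin{problem}
Assume that no closed subspace of the homogeneous compactum $X$ maps continuously onto $\{0,1\}^{\omega_1}$. Is $|X|\le\mathfrak c$?
\end{problem}

Our construction involves infinitely many exponentiations, which suggests one more question.

\begin{problem}
Is there a homogeneous compactum $X$ of countable $\pi$-character such that $\mathfrak c<|X|\le2^{\mathfrak c}$?
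\end{problem}

\end{document}
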